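\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks = true, citecolor = black]{hyperref}

\title[Sharp estimates for radial slices]{Sharp exceptional set estimates for radial slices in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Hd}{\dim_{\mathrm{H}}}
\newcommand{\dist}{\operatorname{dist}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
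\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\begin{abstract} Let $0 < m < n$ be integers, let $t \in (m,m + 1]$, and let $A \subset \R^{n}$ be a Borel set with $0 < \cH^{t}(A) < \infty$. We prove that
\[ \gamma_{n,n - m}(\{V : \Hd (A \cap (x + V)) = t - m\}) > 0 \]
for all $x \in \R^{n}$ outside a set of dimension at most $2m - t$. The bound is optimal when $t < n$, and for $t > m + 1$ there are no exceptional points. The case $n = 2$ solves an endpoint problem left open by Orponen, and the case $m = n - 1$ confirms a conjecture of Mattila.

We also show that at $\cH^{t}$ almost every point of $A$, the planes through that point for which Marstrand's slicing theorem fails form a set of codimension at least $t - m$. This is optimal as well. Both results come from a slicing theorem for arbitrary fractal families of planes, which is proved by playing a maximal incidence inequality against its dual. \end{abstract}

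\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background on slices and exceptional sets} The subject of this paper is the size of the exceptional sets in Marstrand's slicing theorem. Throughout, $0 < m < n$ are integers, and
\[ k := n - m, \qquad N := m(k + 1). \]
The Grassmannian $G(n,k)$ has dimension $mk = N - m$, and $\gamma = \gamma_{n,k}$ is its invariant probability measure. The manifold $\Aff$ of affine $k$-planes in $\R^{n}$ has dimension $N$.

Let $t \in (m,n]$, and let $A \subset \R^{n}$ be a Borel set with $0 < \cH^{t}(A) < \infty$. Marstrand \cite{Mar} in the plane, and Mattila \cite{Ma75} in general, proved that
\begin{equation}\label{eq:slice} \Hd (A \cap (x + V)) = t - m \end{equation}
for $\cH^{t} \times \gamma$ almost all $(x,V) \in A \times G(n,k)$. One can look for exceptions by fixing either variable. For fixed $V$ the answer is known: Orponen \cite{O14} showed that positively many translates of $V$ satisfy \eqref{eq:slice}, unless $V$ lies in a set of dimension at most $N - t$. This matches the sharp bound of Falconer \cite{Fa} for orthogonal projections of measure zero.

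Fixing $x$ leads to the radial slicing problem: how large is the set $E$ of points $x \in \R^{n}$ which fail to satisfy
\begin{equation}\label{eq:radial} \gamma(\{V \in G(n,k) : \Hd (A \cap (x + V)) = t - m\}) > 0? \end{equation}
Mattila and Orponen \cite{MO} proved that $\Hd E \leq m$, and asked in \cite[Question 1.4]{MO} whether $\Hd E \leq 2 - t$ in the plane. For lines in $\R^{n}$, Mattila \cite[Section 2]{Ma23} proposed the bound $2(n - 1) - t$. By \cite{O18,O19}, this is the sharp bound if the slices are merely required to be non-empty.

Orponen \cite{O24} then reached the exponent $2 - t$ in the plane, under a stronger hypothesis: if $\Hd A > t$, then positively many lines through $x$ meet $A$ in dimension at least $t - 1$, for all $x$ outside a set of dimension at most $2 - t$. Whether $\cH^{t}(A) > 0$ suffices was posed there as an open problem, and the paper does not treat $n \geq 3$.

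More recent work goes in other directions. The preprints \cite{R1,R2} determine the dimension of radial projections in $\R^{n}$, rather than that of their fibres. Greenleaf, Palsson, Pham and Psaromiligkos \cite[Theorem 1.7]{GPPP} prove a slicing theorem for very general pinned maps. Their lower bound for the dimension of the fibres is the excess of the dimensions over a threshold, so it tends to zero as the set of pins approaches the critical size.

\subsection{The radial slicing problem} The first result solves the problem for all $n$, $m$ and $t$. For $\xi \in \R^{n} \setminus \{0\}$, let $\gamma_{\xi}$ be the probability measure on $\{V \in G(n,k) : \xi \in V\}$ which is invariant under the orthogonal maps fixing $\xi$. If $k = 1$, it is a point mass.

\begin{thm}\label{t:radial} Let $t \in (m,n]$, and let $A \subset \R^{n}$ be a Borel set with $0 < \cH^{t}(A) < \infty$. There is a set $E \subset \R^{n}$, with
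\[ \Hd E \leq 2m - t \quad \text{if } t \leq m + 1, \qquad E = \emptyset \quad \text{if } t > m + 1 \text{ or } t = n, \]
such that \eqref{eq:radial} holds for every $x \in \R^{n} \setminus E$. Moreover, for such $x$, the equation \eqref{eq:slice} holds for $\cH^{t}$ almost every $y \in A$ and $\gamma_{y - x}$ almost every $V$. \end{thm}

A Borel set of positive $\cH^{t}$ measure has a compact subset of positive and finite measure. So the case $n = 2$ contains the endpoint asked for in \cite{O24}:

\begin{cor} Let $t \in (1,2)$, and let $A \subset \R^{2}$ be a Borel set with $\cH^{t}(A) > 0$. For all $x \in \R^{2}$ outside a set of dimension at most $2 - t$, positively many lines through $x$ meet $A$ in dimension at least $t - 1$. \end{cor}

The hypothesis cannot be weakened further to $\Hd A = t$, see the end of \cite{MO}.

\subsection{Exceptional directions and exceptional planes} The second result bounds the exceptional directions in \eqref{eq:slice} at a typical point of $A$. In contrast with \cite{O14}, these directions may change arbitrarily from point to point.

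\begin{thm}\label{t:pointwise} Let $t \in (m,n]$, and let $A \subset \R^{n}$ be a Borel set with $0 < \cH^{t}(A) < \infty$. Then, for $\cH^{t}$ almost every $y \in A$,
\[ \Hd \{V \in G(n,k) : \Hd (A \cap (y + V)) \neq t - m\} \leq N - t. \] \end{thm}

The closest earlier result is due to D\k{a}browski, Goering and Orponen \cite{DGO}: if every point $y$ of a Borel set $A \subset \R^{2}$ lies on an $s$-dimensional family of lines meeting $A$ only at $y$, then $\Hd A \leq 2 - s$. Theorem \ref{t:pointwise} implies this. It replaces a second point on the line by a slice of the correct dimension, and it applies to all $n$ and $m$.

Behind both theorems is a statement in which the planes have no special structure. Write $W(\delta)$ for the closed $\delta$-neighbourhood of $W$. A compactly supported measure $\mu$ is \emph{$t$-Frostman} if $\mu(B(x,r)) \leq Cr^{t}$ for some $C$ and all balls.

\begin{thm}\label{t:planes} Let $t \in (m,n]$, and let $\mu$ be a $t$-Frostman measure on $\R^{n}$. There is a Borel set $\cE(\mu) \subset \Aff$ with $\Hd \cE(\mu) \leq N + m - t$ such that for every $W \in \Aff \setminus \cE(\mu)$ the weak limit
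\[ \mu_{W} := \lim_{\delta \to 0} \delta^{-m}\mu|_{W(\delta)} \]
exists, and vanishes on all sets of Hausdorff dimension less than $t - m$. \end{thm}

The measure $\mu_{W}$ may be zero. Theorems \ref{t:pointwise} and \ref{t:planes} bear on Mattila's question \cite[Section 2]{Ma23} about exceptional pairs $(x,V)$. Section \ref{s:sharp} shows that the bound in Theorem \ref{t:pointwise} cannot be lowered for any $t \in (m,n]$, and that the bounds in Theorems \ref{t:radial} and \ref{t:planes} cannot be lowered for any $t \in (m,n)$.

\subsection{A maximal incidence estimate} The main tool is the following inequality, where $I_{t}(\mu) = \iint |x - y|^{-t} \, d\mu(x) \, d\mu(y)$.

\begin{thm}\label{t:incidenceIntro} Let $t \in (m,n)$ and $s > N - t$. Let $\mu$ be a measure on $B(1) \subset \R^{n}$, and let $\{\sigma_{y}\}$ be a Borel family of measures on $G(n,k)$ with $\sigma_{y}(B(V,r)) \leq r^{s}$ for all $y,V,r$. Then
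\[ \iint \sup_{\delta > 0} \frac{\mu((y + V)(\delta))}{\delta^{m}} \, d\sigma_{y}(V) \, d\mu(y) \lesssim I_{t}(\mu). \] \end{thm}

This is a special case of Theorem \ref{t:incidence} below, which also contains a dual inequality with the roles of points and planes exchanged. As in \cite{O24}, the analytic input is the classical $L^{2}$-smoothing of the $k$-plane transform.

\subsection{Proof ideas} Consider lines in the plane. A key insight of \cite{O24} is that, if $s + t > 2$, then $s$-dimensional pencils of lines through the points of a $t$-dimensional set form an $(s + 1)$-dimensional family, to which the smoothing estimate applies. There this step uses a quantitative Furstenberg set estimate. Here we observe that the measure $\lambda = \int \sigma_{y} \, d\mu(y)$ on lines satisfies $\lambda(B(\ell,\delta)) \lesssim \delta^{s}\mu(\ell(C\delta))$. The Frostman constant of $\lambda$ is therefore controlled by the very quantity we want to bound. The smoothing estimate only sees the square root of that constant, so the argument closes and gives Theorem \ref{t:incidenceIntro}.

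Applying Theorem \ref{t:incidenceIntro} to the restrictions of $\mu$ to small cubes yields Frostman bounds for the slices. This way of passing from projections to slices is taken from Mattila \cite{Ma24}; see also \cite{O24,MPST}. Now let $\lambda$ be any Frostman measure on lines. Then good bounds for the pencils of $\lambda$ imply good bounds for the slices of $\mu$. By the dual inequality, the converse also holds. Neither bound is known to begin with, but both implications come with a gain. At a fixed scale $\delta$ the two Frostman constants are finite, and the gain shows that the larger one is rarely big, uniformly in $\delta$. This proves Theorem \ref{t:planes}.

It remains to show that the measures $\mu_{W}$ are non-zero. For Theorem \ref{t:radial} this follows by integrating over the planes through $x$. For Theorem \ref{t:pointwise} we zoom into a well-chosen cube, prove a lower bound at a coarse scale, and check that the high frequencies cannot cancel it. That scheme is due to Cohen, Pohoata and Zakharov \cite{CPZ}; compare also \cite{DGO}.

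\subsection*{Notation} Measures are finite, non-negative and Borel, except for Hausdorff measures and Lebesgue measure $\cL^{d}$, and $\|\mu\|$ is the total mass. Balls are closed, and $B(r) := B(0,r)$. The side length of a cube $Q$ is $\ell(Q)$. Constants implied by $\lesssim$ may depend on $n$ and on the exponents in use. Other dependencies will be mentioned.

We use freely Frostman's lemma, the mass distribution principle, and the formula $I_{t}(\mu) = c(p,t)\int |\hat{\mu}(\xi)|^{2}|\xi|^{t - p} \, d\xi$ on $\R^{p}$ for $0 < t < p$, see \cite{Ma95}. If $A$ is Borel and $\cH^{t}(A) < \infty$, the upper density theorem shows that $\cH^{t}$ almost all of $A$ is covered by countably many compact sets $Z \subset A$ such that $\cH^{t}|_{Z}$ is $t$-Frostman. We call such sets \emph{Frostman pieces} of $A$. For compact $Z$, the function $W \mapsto \Hd (Z \cap W)$ is Borel, because the contents $\cH^{\alpha}_{\infty}(Z \cap W)$ are upper semicontinuous in $W$.

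\section{Incidence estimates via the $k$-plane transform}\label{s:incidences}

\subsection{Coordinates and duality} Write points of $\R^{n}$ as $z = (u,v) \in \R^{m} \times \R^{k}$. For $a \in \R^{m}$ and an $(m \times k)$-matrix $M$, write $w = (a,M) \in \R^{N}$ and
\[ \Phi(z,w) := u - a - Mv, \qquad W_{w} := \{z \in \R^{n} : \Phi(z,w) = 0\}. \]
After a permutation of the coordinates, any $k$-plane has the form $W_{w}$ with $M \in [-1,1]^{mk}$: choose the largest minor of a basis of its direction, and use Cramer's rule. Thus $\Aff$ is covered by finitely many \emph{charts} $\R^{m} \times [-1,1]^{mk}$. We work in one chart at a time, and identify $w$ with $W_{w}$. Dilations of $\R^{n}$ rescale $a$ and fix $M$. So a bounded set of points and a bounded set of planes can be moved simultaneously into $[-1,1]^{n}$ and $[-1,1]^{N}$.

In this section, $\Pi_{\theta} \colon \R^{p} \to \R^{m}$, $\theta \in [-1,1]^{d}$, stands for either of the following families of linear maps:
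\begin{itemize}
\item[(P)] $p = n$, $d = mk$, $\theta = M$, and $\Pi_{M}(u,v) = u - Mv$;
\item[(P$^{\ast}$)] $p = N$, $d = k$, $\theta = v$, and $\Pi_{v}(a,M) = a + Mv$.
\end{itemize}
In both cases $p + d = N + k$. The fibres $\Pi_{\theta}^{-1}\{b\}$ are indexed by
\[ \omega = (b,\theta) \in \Omega := \R^{m} \times [-1,1]^{d}. \]
In case (P) we have $\omega = w$, and the fibre is $W_{w}$. In case (P$^{\ast}$) we have $\omega = z$, and the fibre consists of the planes through $z$. For a measure $\mu$ on $\R^{p}$, let
\[ \mu_{\omega,\delta} := \delta^{-m}\mu|_{\{x \,:\, |\Pi_{\theta}x - b| \leq \delta\}} \quad \text{and} \quad \cM\mu(\omega) := \sup_{\delta > 0} \|\mu_{\omega,\delta}\|. \]
In case (P), note that
\begin{equation}\label{eq:ellipsoid} W_{w}(\delta) = \Pi_{M}^{-1}(a + \delta U_{M}), \end{equation}
where $U_{M} := \Pi_{M}(B(1))$ is an ellipsoid with $B(1) \subset U_{M} \subset B(C)$.

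\subsection{Frequency decomposition} Fix a real, even Schwartz function $\phi$ on $\R^{m}$ with $\mathbf{1}_{B(1)} \leq \hat{\phi} \leq \mathbf{1}_{B(2)}$. Put $\phi_{j} := 2^{jm}\phi(2^{j}\,\cdot)$, $\psi_{0} := \phi_{0}$, and $\psi_{j} := \phi_{j} - \phi_{j - 1}$ for $j \geq 1$. For a measure $\mu$ on $[-1,1]^{p}$ and $j \geq 0$, define
\[ g_{j}(b,\theta) := \int \psi_{j}(b - \Pi_{\theta}x) \, d\mu(x), \qquad G_{j}(\omega) := \sup_{\omega' \in \Omega} \frac{|g_{j}(\omega')|}{(1 + 2^{j}|\omega - \omega'|)^{m + d}}. \]
Thus $G_{j}$ is Peetre's maximal function \cite{Pe} of $g_{j}$. Finally, let
\[ S_{j} := \sum_{i = 0}^{j} G_{i}, \qquad S = S[\mu] := \sum_{i = 0}^{\infty} G_{i}, \qquad F := \sum_{i = 0}^{\infty} g_{i} \quad \text{on } \{S < \infty\}. \]

\begin{lemma}\label{l:density} Let $\mu$ be a measure on $[-1,1]^{p}$, and let $\omega = (b,\theta) \in \Omega$.
\begin{itemize}
\item[(i)] For $C \geq 1$ and $j \geq 0$, we have $\|\mu_{\omega,C2^{-j}}\| \lesssim_{C} S_{j}(\omega)$. In particular, $\cM\mu(\omega) \lesssim S(\omega) + \|\mu\|$.
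\item[(ii)] If $S(\omega) < \infty$, then $\delta^{-m}(\Pi_{\theta}\mu)(b + \delta U) \to F(\omega)\cL^{m}(U)$ as $\delta \to 0$, for every ellipsoid $U \subset \R^{m}$ centred at the origin.
\end{itemize} \end{lemma}

\begin{proof} Let $h$ be a Schwartz function with $\spt \hat{h} \subset B(R)$, and let $h_{\delta} := \delta^{-m}h(\cdot/\delta)$ for $\delta \in (0,1]$. With convolutions taken in the variable $b$,
\begin{equation}\label{eq:expand} (\Pi_{\theta}\mu \ast h_{\delta})(b) = \sum_{i \geq 0} (g_{i} \ast h_{\delta})(\omega). \end{equation}
The terms with $i \geq 1$ and $2^{i - 1} \geq R/\delta$ vanish. The others satisfy
\begin{equation}\label{eq:dominate} |(g_{i} \ast h_{\delta})(\omega)| \leq G_{i}(\omega)\int (1 + 2^{i}\delta|c|)^{m + d}|h(c)| \, dc \lesssim_{h} G_{i}(\omega). \end{equation}
Choosing $R = 1$, $h \geq \mathbf{1}_{B(C)}$ and $\delta = 2^{-j}$ proves (i).

For (ii), define the measures $\rho_{\delta}$ on $\R^{m}$ by $\int h \, d\rho_{\delta} = (\Pi_{\theta}\mu \ast h_{\delta})(b)$. By \eqref{eq:expand}, \eqref{eq:dominate} and dominated convergence, $\int h \, d\rho_{\delta} \to F(\omega)\int h$ whenever $\hat{h} \in C^{\infty}_{c}$. Such functions are dense in the Schwartz space, and $\rho_{\delta}(B(r)) \leq r^{m}\cM\mu(\omega)$ for all $r,\delta$. Hence the convergence holds for all Schwartz functions. So $\rho_{\delta} \to F(\omega)\cL^{m}$ vaguely, and (ii) follows because $\cL^{m}(\partial U) = 0$. \end{proof}

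The next lemma is the smoothing estimate. Let $\mathcal{D}_{j}$ be the partition of $\Omega$ into dyadic cubes of side $2^{-j}$.

\begin{lemma}\label{l:smoothing} Let $\mu$ be a measure on $[-1,1]^{p}$, and let $t \in (0,p)$. Then
\[ \sum_{q \in \mathcal{D}_{j}} \sup_{q} G_{j}^{2} \lesssim 2^{j(N + m - t)}I_{t}(\mu), \qquad j \geq 0. \] \end{lemma}

\begin{proof} Write $R := 2^{j}$. We have
\[ \sup_{q} G_{j}^{2} \leq \sum_{q' \in \mathcal{D}_{j}} (1 + R\dist(q,q'))^{-2(m + d)}\sup_{q'} |g_{j}|^{2}. \]
Summing over $q$, and using the Sobolev embedding in each cube $q'$, gives
\[ \sum_{q \in \mathcal{D}_{j}} \sup_{q} G_{j}^{2} \lesssim R^{m + d}\sum_{l = 0}^{m + d} R^{-2l}\|\nabla^{l}g_{j}\|_{L^{2}(\Omega)}^{2}. \]
A $\theta$-derivative of $\psi_{j}(b - \Pi_{\theta}x)$ equals, up to sign, a $b$-derivative multiplied by a coordinate of $x$. So a derivative of $g_{j}$ of order $l$ is the difference of two functions of the form $(\partial\psi_{j}) \ast \Pi_{\theta}\mu'$, where $\partial$ has order $l$ and $0 \leq \mu' \leq \mu$. Let $\varrho$ be the image of Lebesgue measure on $\spt \hat{\psi}_{j} \times [-1,1]^{d}$ under $(\eta,\theta) \mapsto \Pi_{\theta}^{T}\eta$. By Plancherel in the variable $b$, and since $p + d = N + k$, it suffices to show that
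\begin{equation}\label{eq:trace} \int |\widehat{\mu'}|^{2} \, d\varrho \lesssim R^{p - k - t}I_{t}(\mu'). \end{equation}

The vector $\Pi_{\theta}^{T}\eta$ equals $(\eta,-M^{T}\eta)$ in case (P), and $(\eta,\eta v^{T})$ in case (P$^{\ast}$). Hence $\spt \varrho \subset B(CR)$. We claim that unit balls have $\varrho$ measure $\lesssim R^{-k}$. This is clear for $j = 0$, so assume that $|\eta| \sim R$. If $\Pi_{\theta}^{T}\eta$ lies in a given unit ball, then $\eta$ is confined to a unit ball of $\R^{m}$. Fix such an $\eta$, and an index $i$ with $|\eta_{i}| \sim R$. In case (P), once the other rows of $M$ are fixed, the $i$th row is confined to a ball of radius $\lesssim R^{-1}$ in $\R^{k}$. In case (P$^{\ast}$), the same is true of $v$. This proves the claim.

Let $\chi \in C^{\infty}_{c}(\R^{p})$ be even and equal to $1$ on $[-1,1]^{p}$. Then $\widehat{\mu'} = \widehat{\mu'} \ast \hat{\chi}$, so $|\widehat{\mu'}|^{2} \lesssim |\widehat{\mu'}|^{2} \ast |\hat{\chi}|$. By the previous paragraph,
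\[ (\varrho \ast |\hat{\chi}|)(\xi) \lesssim R^{-k}(1 + |\xi|/R)^{-p} \leq R^{p - k - t}|\xi|^{t - p}, \]
and \eqref{eq:trace} follows from the Fourier formula for $I_{t}(\mu')$. \end{proof}

\subsection{Estimating incidences} By Lemma \ref{l:smoothing} and Cauchy--Schwarz, every measure $\lambda$ on $\Omega$ satisfies
\begin{equation}\label{eq:CS} \int G_{j} \, d\lambda \lesssim \Big( 2^{j(N + m - t)}I_{t}(\mu)\sum_{q \in \mathcal{D}_{j}} \lambda(q)^{2} \Big)^{1/2}. \end{equation}
Since $\sum_{q} \lambda(q)^{2} \lesssim 2^{-j\beta}I_{\beta}(\lambda)$, we obtain a maximal, non-endpoint relative of the incidence inequality in \cite{O24}.

\begin{cor}\label{c:trace} Let $t \in (0,p)$ and $\beta > N + m - t$. If $\mu$ is a measure on $[-1,1]^{p}$ and $\lambda$ is a measure on $\Omega$, then
\[ \int S[\mu] \, d\lambda \lesssim \sqrt{I_{t}(\mu)I_{\beta}(\lambda)}. \]
If both energies are finite, then $\cM\mu \in L^{1}(\lambda)$. \end{cor}

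\begin{definition} Let $\mu$ be a measure on $\R^{p}$, and let $s,K > 0$. A measure $\Lambda$ on $\R^{p} \times [-1,1]^{d}$ is a \emph{$(\mu,s,K)$-measure} if
\[ \Lambda(Z \times B(\theta,r)) \leq Kr^{s}\mu(Z) \]
for all Borel sets $Z \subset \R^{p}$ and all balls $B(\theta,r)$. \end{definition}

In view of \eqref{eq:ellipsoid}, part (iii) of the next theorem contains Theorem \ref{t:incidenceIntro}.

\begin{thm}\label{t:incidence} Let $t \in (0,p)$ and $\kappa := s + t - N > 0$. Let $\mu$ be a measure on $\R^{p}$ with $I_{t}(\mu) < \infty$, let $\Lambda$ be a $(\mu,s,K)$-measure, and let $\lambda$ be the image of $\Lambda$ under $(x,\theta) \mapsto (\Pi_{\theta}x,\theta) \in \Omega$.
\begin{itemize}
\item[(i)] If $\spt \mu \subset [-1,1]^{p}$, then $\int G_{j} \, d\lambda \lesssim 2^{-j\kappa/2}KI_{t}(\mu)$ for $j \geq 0$.
\item[(ii)] If $\spt \mu \subset [-1,1]^{p}$, then $\lambda$ vanishes on all sets of dimension less than $m + s$.
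\item[(iii)] If $\spt \mu \subset B(x_{0},r)$, then $\int \cM\mu \, d\lambda \lesssim Kr^{t - m}I_{t}(\mu)$.
\end{itemize} \end{thm}

\begin{proof} Assume first that $\spt \mu \subset [-1,1]^{p}$. Fix $\omega = (b,\theta)$, and put $C := \sqrt{m + d}$. If $x \in [-1,1]^{p}$ and $(\Pi_{\theta'}x,\theta') \in B(\omega,C2^{-j})$, then $|\theta' - \theta| \leq C2^{-j}$ and $|\Pi_{\theta}x - b| \lesssim 2^{-j}$. So the hypothesis on $\Lambda$ and Lemma \ref{l:density}(i) give
\begin{equation}\label{eq:ball} \lambda(B(\omega,C2^{-j})) \lesssim K2^{-j(m + s)}S_{j}(\omega). \end{equation}
Integrating, we find $\sum_{q \in \mathcal{D}_{j}} \lambda(q)^{2} \lesssim K2^{-j(m + s)}\int S_{j} \, d\lambda$. Now \eqref{eq:CS} becomes
\begin{equation}\label{eq:selfbound} \int G_{j} \, d\lambda \lesssim 2^{-j\kappa/2}\Big( KI_{t}(\mu)\int S_{j} \, d\lambda \Big)^{1/2}. \end{equation}
Summing over $0 \leq j \leq J$ yields
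\[ \int S_{J} \, d\lambda \lesssim \Big( KI_{t}(\mu)\int S_{J} \, d\lambda \Big)^{1/2}. \]
The integral is finite, because $S_{J}$ is bounded. Hence $\int S_{J} \, d\lambda \lesssim KI_{t}(\mu)$ for all $J$, and (i) follows from \eqref{eq:selfbound}. In particular $S < \infty$ almost everywhere, so \eqref{eq:ball} and the mass distribution principle give (ii).

Since $\|\mu\|\|\lambda\| \lesssim K\|\mu\|^{2} \lesssim KI_{t}(\mu)$, Lemma \ref{l:density}(i) gives (iii) for the ball $B(1)$. For a general ball, apply the map $x \mapsto (x - x_{0})/r$. It preserves the hypothesis on $\Lambda$, multiplies $I_{t}(\mu)$ by $r^{t}$, and multiplies
\[ \cM\mu(\Pi_{\theta}x,\theta) = \sup_{\delta > 0} \delta^{-m}\mu(\{x' : |\Pi_{\theta}(x' - x)| \leq \delta\}) \]
by $r^{m}$. \end{proof}

\section{Slicing along fractal families of planes}\label{s:planes}

This section proves Theorem \ref{t:planes}, starting with a version at scale $\delta$. Let $\mu$ be a measure on $[-1,1]^{n}$ and $\lambda$ a measure on $[-1,1]^{N}$. We use the notation of Section \ref{s:incidences} with the family (P) for $\mu$, and with (P$^{\ast}$) for $\lambda$. The \emph{incidence measure}
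\[ \Gamma_{\delta} := \delta^{-m}(\mu \times \lambda)|_{\{|\Phi| \leq \delta\}} \]
can be written in two ways:
\begin{equation}\label{eq:twoWays} d\Gamma_{\delta}(z,w) = d\mu_{w,\delta}(z) \, d\lambda(w) = d\lambda_{z,\delta}(w) \, d\mu(z). \end{equation}
For $\alpha > 0$, $z = (u,v) \in [-1,1]^{n}$ and $w \in [-1,1]^{N}$, define
\[ X^{\alpha}_{\delta}(z,w) := \sup_{r \in 2^{\Z}} r^{-\alpha}\mu_{w,\delta}(\R^{m} \times B(v,r)). \]
Directly from the definition,
\begin{equation}\label{eq:restrict} \mu_{w,\delta}(\{z \in \R^{m} \times B(v_{0},r) : X_{\delta}^{\alpha}(z,w) \leq K\}) \leq K(4r)^{\alpha} \end{equation}
for all $v_{0} \in \R^{k}$ and $r,K > 0$. Indeed, if the set contains a point $(u,v)$, then $B(v_{0},r)$ lies in a ball centred at $v$ whose radius is dyadic and at most $4r$.

\begin{thm}\label{t:discrete} Let $t \in (m,n]$ and $\beta \in (m,N]$ satisfy $t + \beta > N + m$. Assume that $\mu$ is $t$-Frostman and $\lambda$ is $\beta$-Frostman. Then
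\[ \lim_{K \to \infty} \sup_{0 < \delta \leq 1} \Gamma_{\delta}(\{X^{\alpha}_{\delta} > K\}) = 0, \qquad \alpha \in (0,t - m). \] \end{thm}

\begin{proof} Implicit constants may depend on $\mu$ and $\lambda$, but not on $\delta$, $K$, or the parameter $L$ below. Since $v$ ranges over a bounded set, $X^{\alpha}_{\delta} \lesssim X_{\delta}^{\alpha'}$ for $\alpha \leq \alpha'$. So we may increase $\alpha < t - m$, and choose $s \in (0,\beta - m)$, in such a way that $\alpha + s > N - m$. Fix also
\[ t' \in (\alpha + m,t) \quad \text{and} \quad \beta' \in (s + m,\beta). \]
Then $I_{t'}(\mu)$ and $I_{\beta'}(\lambda)$ are finite, and
\begin{equation}\label{eq:exponents} s + t' > N, \qquad \alpha + \beta' > N, \qquad t' + \beta' > N + m. \end{equation}
Abbreviate $X := X^{\alpha}_{\delta}$, and define its dual
\[ Y(z,w) := \sup_{r \in 2^{\Z}} r^{-s}\lambda_{z,\delta}(\R^{m} \times B(M,r)), \qquad w = (a,M). \]

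\emph{Step 1: large and small radii.} For $L \geq 1$, let
\[ H_{L} := \{(z,w) : \cM\mu(w) \leq L \text{ and } \cM\lambda(z) \leq L\}. \]
By \eqref{eq:twoWays},
\begin{equation}\label{eq:HL} \Gamma_{\delta}(H_{L}^{c}) \leq \int_{\{\cM\mu > L\}} \cM\mu \, d\lambda + \int_{\{\cM\lambda > L\}} \cM\lambda \, d\mu. \end{equation}
The right hand side does not depend on $\delta$. It tends to zero as $L \to \infty$, by \eqref{eq:exponents} and Corollary \ref{c:trace} applied to both families.

If $r \leq \delta$, the set $\{(u',v') : |v' - v| \leq r, \, |u' - a - Mv'| \leq \delta\}$ can be covered by $\lesssim (\delta/r)^{m}$ balls of radius $r$. Hence
\[ \mu_{w,\delta}(\R^{m} \times B(v,r)) \lesssim r^{t - m} \leq r^{\alpha}, \qquad r \leq \delta. \]
Similarly $\lambda_{z,\delta}(\R^{m} \times B(M,r)) \lesssim r^{s}$ for $r \leq \delta$. In particular, $X$ and $Y$ are finite everywhere. From now on let $K \geq L$ exceed the implicit constants in these two estimates. If $(z,w) \in H_{L}$ and $X(z,w) > K$, then
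\begin{equation}\label{eq:witness} \mu_{w,\delta}(\R^{m} \times B(v,r)) > Kr^{\alpha} \quad \text{for some dyadic } r \in [\delta,(L/K)^{1/\alpha}]. \end{equation}

\emph{Step 2: a bound for $Y$ gives a better bound for $X$.} Let $\Lambda$ be the image of $\Gamma_{\delta}|_{\{Y \leq 2K\}}$ under $(z,(a,M)) \mapsto (z,M)$. By \eqref{eq:twoWays} and the analogue of \eqref{eq:restrict} for $Y$, this is a $(\mu,s,2 \cdot 4^{s}K)$-measure.

Fix a dyadic number $r \geq \delta$. For a dyadic cube $Q \subset \R^{n}$ of side $r$, let $Q^{\ast}$ be the concentric ball of radius $Cr$, with $C = C(n)$ large. Suppose that $z = (u,v) \in Q$ and $|\Phi(z,w)| \leq \delta$. If $z' \in \R^{m} \times B(v,r)$ and $|\Phi(z',w)| \leq \delta$, then $|\Pi_{M}(z' - z)| \leq 2\delta$, and consequently $z' \in Q^{\ast}$. Therefore
\[ \mu_{w,\delta}(\R^{m} \times B(v,r)) \leq 2^{m}\cM(\mu|_{Q^{\ast}})(\Pi_{M}z,M). \]
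The restriction of $\Lambda$ to $\{z \in Q\}$ is a $(\mu|_{Q^{\ast}},s,2 \cdot 4^{s}K)$-measure. We apply Theorem \ref{t:incidence}(iii) to it, which is allowed since $s + t' > N$. The balls $Q^{\ast}$ have bounded overlap, so summing over $Q$ gives
\[ \int_{\{Y \leq 2K\}} \mu_{w,\delta}(\R^{m} \times B(v,r)) \, d\Gamma_{\delta}(z,w) \lesssim Kr^{t' - m}\sum_{Q} I_{t'}(\mu|_{Q^{\ast}}) \lesssim Kr^{t' - m}. \]
By \eqref{eq:witness} and Chebyshev's inequality,
\begin{equation}\label{eq:XY} \Gamma_{\delta}(H_{L} \cap \{X > K, \, Y \leq 2K\}) \lesssim \sum_{r \leq (L/K)^{1/\alpha}} r^{t' - m - \alpha} \lesssim (L/K)^{\epsilon}, \end{equation}
where the sum is over dyadic $r$, and
\[ \epsilon := \min\{(t' - m - \alpha)/\alpha, \, (\beta' - m - s)/s\} > 0. \]

\emph{Step 3: the dual bound.} By \eqref{eq:twoWays} and \eqref{eq:restrict}, the image of $\Gamma_{\delta}|_{\{X \leq 2K\}}$ under $((u,v),w) \mapsto (w,v)$ is a $(\lambda,\alpha,2 \cdot 4^{\alpha}K)$-measure. If $Q \subset \R^{N}$ is a dyadic cube of side $r \geq \delta$, $w \in Q$, and $|\Phi(z,w)| \leq \delta$, then as above
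\[ \lambda_{z,\delta}(\R^{m} \times B(M,r)) \leq 2^{m}\cM(\lambda|_{Q^{\ast}})(\Pi_{v}w,v). \]
Since $\alpha + \beta' > N$, Theorem \ref{t:incidence}(iii) for the family (P$^{\ast}$) shows that the $\Gamma_{\delta}$-integral of the left hand side over $\{X \leq 2K\}$ is $\lesssim Kr^{\beta' - m}$. Using the analogue of \eqref{eq:witness} for $Y$, we obtain
\begin{equation}\label{eq:YX} \Gamma_{\delta}(H_{L} \cap \{Y > K, \, X \leq 2K\}) \lesssim \sum_{r \leq (L/K)^{1/s}} r^{\beta' - m - s} \lesssim (L/K)^{\epsilon}. \end{equation}

\emph{Step 4: conclusion.} Together, \eqref{eq:XY} and \eqref{eq:YX} give
\[ \Gamma_{\delta}(H_{L} \cap \{K < \max\{X,Y\} \leq 2K\}) \lesssim (L/K)^{\epsilon}. \]
Apply this with $K,2K,4K,\ldots$, and recall that $\max\{X,Y\}$ is finite everywhere. It follows that $\Gamma_{\delta}(H_{L} \cap \{X > K\}) \lesssim (L/K)^{\epsilon}$. Letting first $K \to \infty$, and then $L \to \infty$ in \eqref{eq:HL}, finishes the proof. \end{proof}

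\begin{proof}[Proof of Theorem \ref{t:planes}] It suffices to treat a bounded part of one chart. After a dilation, we may assume that $\spt \mu \subset [-1,1]^{n}$, and consider only $w \in [-1,1]^{N}$. Let $\mathcal{F}$ be a countable dense set of non-negative continuous functions on $[-1,1]^{n}$ which contains the constant $1$. For $\alpha \in (0,t - m)$ and $K \in \N$, define the Borel function
\[ e_{\alpha,K}(w) := \liminf_{j \to \infty} \mu_{w,2^{-j}}(\{z : X^{\alpha}_{2^{-j}}(z,w) > K\}). \]
Let $\cE$ be the Borel set of those $w$ for which either $S[f\mu](w) = \infty$ for some $f \in \mathcal{F}$, or $\inf_{K} e_{\alpha,K}(w) > 0$ for some rational $\alpha \in (0,t - m)$.

Let $\lambda$ be a $\beta$-Frostman measure on $[-1,1]^{N}$ with $N + m - t < \beta \leq N$. Then $\beta > m$, since $N \geq n$. Corollary \ref{c:trace}, with exponents slightly below $t$ and $\beta$, shows that $S[f\mu] < \infty$ holds $\lambda$ almost everywhere for each $f \in \mathcal{F}$. By Fatou's lemma and Theorem \ref{t:discrete},
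\[ \int e_{\alpha,K} \, d\lambda \leq \sup_{0 < \delta \leq 1} \Gamma_{\delta}(\{X^{\alpha}_{\delta} > K\}) \to 0, \qquad K \to \infty. \]
So $\lambda(\cE) = 0$, and Frostman's lemma gives $\Hd \cE \leq N + m - t$.

Fix $w \notin \cE$. Lemma \ref{l:density}(ii) applies to each $f\mu$ with $f \in \mathcal{F}$. Together with \eqref{eq:ellipsoid}, it shows that $\mu_{w,\delta}$ converges weakly to a measure $\mu_{w}$, and that $\delta^{-m}\mu|_{W_{w}(\delta)}$ converges weakly to a positive multiple of $\mu_{w}$. Split $\mu_{w,2^{-j}}$ into its restrictions to $\{X^{\alpha}_{2^{-j}} \leq K\}$ and $\{X^{\alpha}_{2^{-j}} > K\}$. Pass to a subsequence along which both parts converge and the $\liminf$ defining $e_{\alpha,K}(w)$ is attained. By \eqref{eq:restrict}, this exhibits $\mu_{w}$ as the sum of an $\alpha$-Frostman measure and a measure of mass $e_{\alpha,K}(w)$. If $\Hd Z < \alpha < t - m$ with $\alpha$ rational, we conclude that $\mu_{w}(Z) \leq \inf_{K} e_{\alpha,K}(w) = 0$. \end{proof}

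\section{Proof of the radial slicing theorem}\label{s:radial}

Let $\mu$ be a $t$-Frostman measure on $\R^{n}$, where $t \in (m,n]$. For $x \in \R^{n}$, write
\[ f_{x,\delta}(V) := \delta^{-m}\mu((x + V)(\delta)), \qquad \cV_{x} := \{V : \Hd (\spt \mu \cap (x + V)) < t - m\}. \]

\begin{definition} A point $x \notin \spt \mu$ is \emph{good for $\mu$} if, along some sequence $\delta \to 0$, the functions $f_{x,\delta}$ converge weakly in $L^{1}(\gamma)$ to a function which vanishes $\gamma$ almost everywhere on $\cV_{x}$. The other points of $\R^{n} \setminus \spt \mu$ are \emph{bad}. \end{definition}

\begin{lemma}\label{l:good} If $x$ is good for $\mu$, then the measure $\int \gamma_{y - x} \, d\mu(y)$ is absolutely continuous with respect to $\gamma$, and vanishes on $\cV_{x}$. \end{lemma}

\begin{proof} For $0 < \delta < |\xi|$, the set $\{V : \dist(\xi,V) \leq \delta\}$ has $\gamma$ measure $\sim (\delta/|\xi|)^{m}$. The normalised restrictions of $\gamma$ to these sets converge weakly to $\gamma_{\xi}$ as $\delta \to 0$, because every limit point has the support and the invariance which characterise $\gamma_{\xi}$. Let $f$ be the weak limit in the definition, and let $h \geq 0$ be continuous on $G(n,k)$. By Fubini's theorem and Fatou's lemma,
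\[ \int hf \, d\gamma = \lim \int \delta^{-m}\int_{\{V : \dist(y - x,V) \leq \delta\}} h \, d\gamma \, d\mu(y) \geq c\iint h \, d\gamma_{y - x} \, d\mu(y), \]
where $c > 0$ does not depend on $h$. Thus $\int \gamma_{y - x} \, d\mu(y) \leq c^{-1}f\gamma$. \end{proof}

\begin{proposition}\label{p:small} If $t \leq m + 1$, the bad points form a set of dimension at most $2m - t$. \end{proposition}

\begin{proof} We may assume that $\spt \mu \subset [-1,1]^{n}$. Let $E_{\mu}$ be the Borel set of points $x$ such that
\[ \gamma(\{V : x + V \in \cE(\mu)\}) > 0 \quad \text{or} \quad \int \sup_{\delta > 0} f_{x,\delta} \, d\gamma = \infty. \]
If $x \notin E_{\mu}$, then $f_{x,\delta}(V) \to \|\mu_{x + V}\|$ in $L^{1}(\gamma)$, by Theorem \ref{t:planes} and dominated convergence. The same theorem shows that $\mu_{x + V} = 0$ for almost every $V \in \cV_{x}$. So every bad point lies in $E_{\mu}$.

Suppose that $\Hd E_{\mu} > 2m - t$. Since $0 \leq 2m - t < m$, there are $s \in (2m - t,m)$ and a probability measure $\nu$, compactly supported in $E_{\mu}$, with $I_{s}(\nu) < \infty$. Fix a chart, and let $\lambda$ be the image of $\nu \times \cL^{mk}|_{[-1,1]^{mk}}$ under $(x,M) \mapsto (\Pi_{M}x,M)$. For $\xi = (u,v) \neq 0$,
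\[ \cL^{mk}(\{M \in [-1,1]^{mk} : |\Pi_{M}\xi| \leq r\}) \lesssim \min\{1,(r/|\xi|)^{m}\} \leq (r/|\xi|)^{s}. \]
Indeed, if $|v| \geq c|\xi|$, each row of $M$ is confined to a slab of width $\lesssim r/|\xi|$. If $|v| < c|\xi|$ and $c$ is small, then $|\Pi_{M}\xi| \gtrsim |\xi|$ for all $M$. It follows that
\[ (\lambda \times \lambda)(\{|w - w'| \leq r\}) \lesssim_{\nu} r^{mk + s}, \qquad r > 0. \]
Since $mk + s > N + m - t$, we have $I_{\beta}(\lambda) < \infty$ for some $\beta > N + m - t$. Hence $\lambda(\cE(\mu)) = 0$. Also $\cM\mu \in L^{1}(\lambda)$, by Corollary \ref{c:trace} with an exponent slightly below $t$. This holds in every chart, and in each chart $\gamma$ is comparable to $\cL^{mk}$. By Fubini's theorem $\nu(E_{\mu}) = 0$, a contradiction. \end{proof}

The range $t > m + 1$ only needs an energy estimate.

\begin{proposition}\label{p:large} If $t > m + 1$, there are no bad points. \end{proposition}

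\begin{proof} We first note that, for linearly independent $\xi,\zeta \in \R^{n}$,
\begin{equation}\label{eq:twoPoints} \gamma(\{V : \dist(\xi,V) \leq \delta \text{ and } \dist(\zeta,V) \leq \delta\}) \lesssim \delta^{2m}|\xi \wedge \zeta|^{-m}. \end{equation}
To see this, let $T$ be an $(m \times n)$-matrix with independent standard Gaussian entries. Conditioned on $\|T\| \leq 1$, the plane $V = \ker T$ has law $\gamma$, and the event in \eqref{eq:twoPoints} implies $|T\xi|,|T\zeta| \leq \delta$. The vector $(T\xi,T\zeta) \in \R^{2m}$ has density at most $|\xi \wedge \zeta|^{-m}$, so \eqref{eq:twoPoints} follows.

Fix $x \notin \spt \mu$ and $\alpha \in (0,t - m)$, and allow the constants to depend on $x$ and $\mu$. Let $\ell_{y}$ be the line through $x$ and $y$. For $r \leq R$, a covering by $r$-balls shows that $\mu(B(y,R) \cap \ell_{y}(r)) \lesssim Rr^{t - 1}$. Write $\rho_{V,\delta} := \delta^{-m}\mu|_{(x + V)(\delta)}$. By \eqref{eq:twoPoints},
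\[ \int I_{\alpha}(\rho_{V,\delta}) \, d\gamma(V) \lesssim \iint \frac{d\mu(z) \, d\mu(y)}{|y - z|^{\alpha}\dist(z,\ell_{y})^{m}} \lesssim \sum_{r \leq R \lesssim 1} R^{1 - \alpha}r^{t - 1 - m} \lesssim 1, \]
where $r$ and $R$ are dyadic. The ratio
\[ c_{\delta}(V) := f_{x,\delta}(V)^{2}/I_{\alpha}(\rho_{V,\delta}), \qquad \text{with } 0/0 := 0, \]
is uniformly bounded, because $\spt \mu$ is bounded. So the functions $f_{x,\delta}$ are bounded in $L^{2}(\gamma)$, and converge weakly to some $f$ along a sequence $\delta \to 0$. We fix this sequence independently of $\alpha$.

Let $\cV^{\alpha} := \{V : \Hd (\spt \mu \cap (x + V)) < \alpha\}$. If $V \in \cV^{\alpha}$, then $c_{\delta}(V) \to 0$ as $\delta \to 0$. Otherwise a weak limit of the measures $\rho_{V,\delta}/\|\rho_{V,\delta}\|$ would be a probability measure on $\spt \mu \cap (x + V)$ with finite $\alpha$-energy. By Cauchy--Schwarz and dominated convergence,
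\[ \int_{\cV^{\alpha}} f_{x,\delta} \, d\gamma \leq \Big( \int_{\cV^{\alpha}} c_{\delta} \, d\gamma \Big)^{1/2}\Big( \int I_{\alpha}(\rho_{V,\delta}) \, d\gamma(V) \Big)^{1/2} \to 0. \]
Thus $f = 0$ almost everywhere on $\cV^{\alpha}$. Letting $\alpha \nearrow t - m$ shows that $x$ is good. \end{proof}

\begin{proof}[Proof of Theorem \ref{t:radial}] If $t = n = m + 1$, polar coordinates show that, for every $x$, the lines through $x$ which meet $A$ in zero length cover an $\cL^{n}$ null part of $A$. Both claims then hold with $E = \emptyset$.

In the other cases, take Frostman pieces covering almost all of $A$, and intersect them with all balls with rational centre and radius. This gives countably many Frostman pieces $Z_{i}$ such that, for every $x$, those not containing $x$ still cover $\cH^{t}$ almost all of $A$. Let $E$ be the set of points which are bad for some $\cH^{t}|_{Z_{i}}$. Propositions \ref{p:small} and \ref{p:large} give the stated bounds for $E$.

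Fix $x \notin E$. By Lemma \ref{l:good}, the non-zero measure $\int_{A} \gamma_{y - x} \, d\cH^{t}(y)$ is absolutely continuous with respect to $\gamma$, and is carried by a Borel set of planes $V$ with $\Hd (A \cap (x + V)) \geq t - m$. On the other hand, \cite[Proposition 5.1]{MO} says that if $A$ is a Borel set with $\Hd A > m$, then for every $x$ we have $\Hd (A \cap (x + V)) \leq \Hd A - m$ for $\gamma$ almost every $V$. So the measure is carried by planes satisfying \eqref{eq:slice}, which proves both claims. \end{proof}

\section{An estimate for heavy planes}\label{s:heavy}

Theorem \ref{t:pointwise} also requires an upper bound for the slices. The next proposition is an estimate of Furstenberg type, in the range where $L^{2}$ methods suffice. The planar case follows from \cite[Theorem 1.6]{FR}. We include a proof for all $n$ and $m$, using a covering device of Katz and Tao \cite{KT}.

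\begin{proposition}\label{p:heavy} Let $t \in (m,n]$, and let $A \subset \R^{n}$ satisfy $\Hd A \leq t$. Then $\{W \in \Aff : \Hd (A \cap W) > t - m\}$ is contained in a Borel set of dimension at most $N + m - t$. \end{proposition}

\begin{proof} The set is empty if $t = n$, so fix $\tau \in (t,n)$. By a countable decomposition and a dilation, we may assume that $A \subset [-\tfrac{1}{2},\tfrac{1}{2}]^{n}$ and $w \in [-1,1]^{N}$. For large $i \in \N$, cover $A$ by disjoint dyadic cubes $Q'$, each meeting $A$, with $\sum \ell(Q')^{\tau} \leq 2^{-i}$. Let $\cQ_{i}$ consist of the maximal dyadic cubes $Q$ such that $\sum_{Q' \subset Q} \ell(Q')^{\tau} \geq \ell(Q)^{\tau}$. Then $\cQ_{i}$ covers $A$, and
\[ \sum_{Q \in \cQ_{i}} \ell(Q)^{\tau} \leq 2^{-i}, \qquad \sum_{Q \in \cQ_{i}, \, Q \subset Q_{0}} \ell(Q)^{\tau} \leq \ell(Q_{0})^{\tau} \quad \text{for all dyadic } Q_{0}. \]
The measure $\mu_{i} := \sum_{Q \in \cQ_{i}} \ell(Q)^{\tau - n}\cL^{n}|_{3Q}$ is supported on $[-1,1]^{n}$ and satisfies $\mu_{i}(B(z,r)) \lesssim r^{\tau}$. Indeed, the cubes with $\ell(Q) \leq r$ are handled by the second inequality above, and each dyadic side length $\ell > r$ contributes $\lesssim \ell^{\tau - n}r^{n}$. Hence $I_{t}(\mu_{i}) \lesssim \|\mu_{i}\| \lesssim 2^{-i}$.

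If $\overline{Q}$ meets $W_{w}$ and $\delta \leq \ell(Q)$, then $\cL^{n}(\{z \in 3Q : |\Phi(z,w)| \leq \delta\}) \gtrsim \delta^{m}\ell(Q)^{k}$. By Fatou's lemma and Lemma \ref{l:density}(i),
\[ h_{i}(w) := \sum_{Q \in \cQ_{i}, \, \overline{Q} \cap W_{w} \neq \emptyset} \ell(Q)^{\tau - m} \lesssim \liminf_{j \to \infty} \|(\mu_{i})_{w,2^{-j}}\| \lesssim S[\mu_{i}](w). \]
Corollary \ref{c:trace} now gives $\int \sum_{i} h_{i} \, d\lambda < \infty$ whenever $I_{\beta}(\lambda) < \infty$ for some $\beta > N + m - t$. So the Borel set $\{\sum_{i} h_{i} = \infty\}$ has dimension at most $N + m - t$. Outside this set $\cH^{\tau - m}(A \cap W_{w}) = 0$. Finally, let $\tau \searrow t$ along a sequence. \end{proof}

\section{Exceptional directions at a typical point}\label{s:pointwise}

In this section we use the family (P). Fix $t \in (m,n]$, $s > N - t$ and $K \geq 1$. Let $\mathcal{P}$ be the set of probability measures $\sigma$ on $[-1,1]^{mk}$ with $\sigma(B(M,r)) \leq Kr^{s}$ for all balls. It is compact in the metric
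\[ \mathbf{d}(\sigma,\sigma') := \sup \Big\{ \Big| \int h \, d\sigma - \int h \, d\sigma' \Big| : h \text{ is $1$-Lipschitz} \Big\}. \]

\begin{lemma}\label{l:positive} There is $\epsilon = \epsilon(n,s,t,K) > 0$ with the following property. Let $\mu$ be a probability measure on $[0,1)^{n}$ with $\mu(Q) \leq 2\ell(Q)^{t}$ for all dyadic cubes $Q$. Let $y \mapsto \sigma_{y} \in \mathcal{P}$ be a Borel map such that $\mathbf{d}(\sigma_{y},\sigma) \leq \epsilon$ for $\mu$ almost all $y$ and some fixed $\sigma \in \mathcal{P}$. Let $\lambda$ be the image of $d\sigma_{y}(M) \, d\mu(y)$ under $(y,M) \mapsto (\Pi_{M}y,M)$. Then $\mu_{W}$ exists and is non-zero for a set of planes $W$ of positive $\lambda$ measure. \end{lemma}

\begin{proof} Fix $t' \in (m,t)$ with $\kappa := s + t' - N > 0$. Then $I_{t'}(\mu) \lesssim 1$. Put
\[ F_{J}(a,M) := \sum_{j = 0}^{J} g_{j}(a,M) = (\Pi_{M}\mu \ast \phi_{J})(a). \]
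By Theorem \ref{t:incidence}(i), we have $S < \infty$ at $\lambda$ almost every point, and
\begin{equation}\label{eq:high} \int |F - F_{J}| \, d\lambda \lesssim K2^{-J\kappa/2}. \end{equation}
The probability measures $\Pi_{M}\mu$ are supported in a fixed ball, so $|\widehat{\Pi_{M}\mu}| \geq \tfrac{1}{2}$ on a fixed neighbourhood of the origin. As $\hat{\phi} \geq \mathbf{1}_{B(1)}$, there is $c = c(n) > 0$ such that
\begin{equation}\label{eq:low} \int F_{J}(\Pi_{M}y,M) \, d\mu(y) = \int \hat{\phi}(2^{-J}\eta)|\widehat{\Pi_{M}\mu}(\eta)|^{2} \, d\eta \geq 3c \end{equation}
for all $M$ and $J$. Choose $J = J(n,s,t,K)$ so that the left hand side of \eqref{eq:high} is at most $c$. For $y \in [0,1)^{n}$, the function
\[ M \mapsto F_{J}(\Pi_{M}y,M) = \int \phi_{J}(\Pi_{M}(y - z)) \, d\mu(z) \]
is $C_{J}$-Lipschitz, where $C_{J}$ depends only on $n$ and $J$. Let $\epsilon := c/C_{J}$. Replacing $\sigma_{y}$ by $\sigma$, and using \eqref{eq:low}, we find $\int F_{J} \, d\lambda \geq 3c - C_{J}\epsilon = 2c$. Thus $\int F \, d\lambda \geq c$.

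By Theorem \ref{t:incidence}(ii), $\lambda(\cE(\mu)) = 0$, since $m + s > N + m - t$. So $\mu_{W_{w}}$ exists for $\lambda$ almost every $w$. Its mass is $F(w)\cL^{m}(U_{M})$, by \eqref{eq:ellipsoid} and Lemma \ref{l:density}(ii). \end{proof}

\begin{proof}[Proof of Theorem \ref{t:pointwise}] It suffices to prove the claim for almost every point of a Frostman piece $Z \subset A$, and for the directions in one chart. Write $\mu := \cH^{t}|_{Z}$. Let
\[ \mathcal{B}_{1} := \{W : \Hd (Z \cap W) < t - m\}, \]
let $\mathcal{B}_{2}$ be the Borel set given by Proposition \ref{p:heavy} for $A$, and put $\mathcal{B} := \mathcal{B}_{1} \cup \mathcal{B}_{2}$. Every plane outside $\mathcal{B}$ meets $A$ in dimension exactly $t - m$. So we need to show that the Borel set
\[ \mathcal{B}^{y} := \{M \in [-1,1]^{mk} : (\Pi_{M}y,M) \in \mathcal{B}\} \]
has dimension at most $N - t$ for $\mu$ almost every $y$.

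Fix a rational $s > N - t$ and $K \in \N$. The set $\{(y,\sigma) \in Z \times \mathcal{P} : \sigma(\mathcal{B}^{y}) = 1\}$ is Borel, so its projection $Z_{0} \subset Z$ is analytic. By Frostman's lemma, it is enough to prove that $\mu(Z_{0}) = 0$ for all such $s$ and $K$.

Suppose that $\mu(Z_{0}) > 0$. The Jankov--von Neumann theorem \cite[Theorem 18.1]{Ke} provides a universally measurable map $y \mapsto \sigma_{y} \in \mathcal{P}$ on $Z_{0}$ with $\sigma_{y}(\mathcal{B}^{y}) = 1$. By Lusin's theorem and the compactness of $\mathcal{P}$, there is a compact set $Z_{1} \subset Z_{0}$ with $\mu(Z_{1}) > 0$ on which this map is continuous and takes values in one ball of radius $\epsilon$. Here $\epsilon$ is the constant of Lemma \ref{l:positive}.

Since $\mu$ is $t$-Frostman, the supremum of $\mu(Z_{1} \cap Q)/\ell(Q)^{t}$ over dyadic cubes is positive and finite. Choose a cube $Q_{0}$ which attains at least half of it. Homotheties preserve directions and dimensions, so we may assume that $Q_{0} = [0,1)^{n}$. Then the normalised restriction $\bar{\mu}$ of $\mu$ to $Z_{1} \cap Q_{0}$ satisfies the hypotheses of Lemma \ref{l:positive}. The corresponding measure $\lambda$ is carried by $\mathcal{B}$, by the choice of $\sigma_{y}$.

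The sets $\mathcal{B}_{2}$ and $\cE(\bar{\mu})$ have dimension at most $N + m - t < m + s$, so they are $\lambda$ null by Theorem \ref{t:incidence}(ii). Hence $\lambda$ almost every plane $W$ lies in $\mathcal{B}_{1} \setminus \cE(\bar{\mu})$. For such $W$, the measure $\bar{\mu}_{W}$ is supported on the set $Z \cap W$ of dimension less than $t - m$. Thus $\bar{\mu}_{W} = 0$ by Theorem \ref{t:planes}. This contradicts Lemma \ref{l:positive}. \end{proof}

\section{Sharpness of the bounds}\label{s:sharp}

The examples are built from the following planar sets, constructed in \cite[Example 1.2 and Section 4]{MO}. Write $\pi_{\theta}(x_{1},x_{2}) := x_{1} + \theta x_{2}$. For every $\tau \in (1,2)$ there exist
\begin{itemize}
\item[(a)] compact sets $A_{0},E_{0} \subset \R^{2}$ with $\Hd A_{0} = \tau$ and $\Hd E_{0} = 2 - \tau$, such that for each $x \in E_{0}$ almost every line through $x$ misses $A_{0}$;
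\item[(b)] compact sets $Z \subset \R^{2}$ and $\Theta \subset \R$ with $\Hd Z = \tau$ and $\Hd \Theta = 2 - \tau$, such that $\cL^{1}(\pi_{\theta}(Z)) = 0$ for all $\theta \in \Theta$.
\end{itemize}

\begin{lemma}\label{l:accessible} Let $t_{0} \in (1,2]$ and $\epsilon > 0$. There is a Borel set $A_{0} \subset \R^{2}$ with $\cH^{t_{0}}(A_{0}) > 0$ such that, for every $y \in A_{0}$, the lines meeting $A_{0}$ exactly in $\{y\}$ form a non-empty set of dimension at least $2 - t_{0} - \epsilon$. \end{lemma}

\begin{proof} For $t_{0} = 2$ this is Nikod\'ym's theorem \cite{Ni}. Otherwise, take $Z,\Theta$ from (b) with $\tau$ slightly above $t_{0}$. Let $\rho$ be a $t_{0}$-Frostman probability measure on $Z$, and let $\sigma$ be an $s$-Frostman probability measure on $\Theta$, where $s > \max\{0,2 - t_{0} - \epsilon\}$.

Having two null projections, $Z$ is totally disconnected. Choose successively finer finite partitions $\cQ_{1},\cQ_{2},\ldots$ of $Z$ into compact sets, with diameters tending to zero, and put $\cQ_{0} := \{Z\}$. Let $\Delta_{i} > 0$ be a lower bound for the distances between the members of $\cQ_{i}$. Choose $\epsilon_{i} > 0$ so small that the tails $r_{i} := \sum_{j \geq i} \epsilon_{j}$ satisfy
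\[ r_{i} \leq \tfrac{1}{4}\Delta_{i} \quad \text{and} \quad |\cQ_{i - 1}|\int \cL^{1}(\pi_{\theta}(Z(r_{i}))) \, d\sigma(\theta) \leq 1/i, \]
where $Z(r)$ is the $r$-neighbourhood of $Z$. Let $\xi_{i,Q}$, for $i \geq 1$ and $Q \in \cQ_{i}$, be independent uniform random points of the unit disc. With $Q_{i}(y)$ the member of $\cQ_{i}$ containing $y$, define
\[ \Psi(y) := y + \sum_{i \geq 1} \epsilon_{i}\xi_{i,Q_{i}(y)}, \qquad y \in Z. \]
The first condition on $r_{i}$ makes $\Psi$ bi-Lipschitz. The set $\Psi(Z)$ is covered by $|\cQ_{i - 1}|$ translates of $Z(r_{i})$. So the second condition and Fatou's lemma show that, for $\sigma$ almost every $\theta$, the set $\pi_{\theta}(\Psi(Z))$ is null for every outcome.

Fix such a $\theta$, and let $y \in Q \in \cQ_{i}$. Conditioned on all variables except $\xi_{i,Q}$, the point $\pi_{\theta}(\Psi(y))$ has an absolutely continuous law, while $\pi_{\theta}(\Psi(Z \setminus Q))$ is a fixed null set. Taking a union over $i$, we see that $\pi_{\theta}(\Psi(y)) \notin \pi_{\theta}(\Psi(Z \setminus \{y\}))$ almost surely. By Fubini's theorem, there are an outcome and a Borel set $Z' \subset Z$ with $\rho(Z') = 1$ such that this holds for every $y \in Z'$ and $\sigma$ almost every $\theta$. Take $A_{0} := \Psi(Z')$. \end{proof}

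\begin{proposition} Let $t \in (m,n]$ and $\epsilon > 0$.
\begin{itemize}
\item[(i)] If $t \leq m + 1$ and $t < n$, there are compact sets $A,E \subset \R^{n}$ with $0 < \cH^{t}(A) < \infty$, $E \neq \emptyset$ and $\Hd E \geq 2m - t - \epsilon$, such that for each $x \in E$ almost every $k$-plane through $x$ misses $A$.
\item[(ii)] There is a compact set $A \subset \R^{n}$ with $0 < \cH^{t}(A) < \infty$ such that
\[ \Hd \{V : \Hd (A \cap (y + V)) < t - m\} \geq N - t - \epsilon, \qquad y \in A. \]
\item[(iii)] If $t < n$, there is a $t$-Frostman measure $\mu$ such that $\delta^{-m}\mu(W(\delta)) \to \infty$ for a set of planes $W$ of dimension at least $N + m - t - \epsilon$.
\end{itemize} \end{proposition}

\begin{proof} In (i) and (ii) it suffices to find a Borel set $A$ with $\cH^{t}(A) > 0$, since we can then pass to a subset.

(i) Let $t_{0} := t - m + 1 \in (1,2]$. We first find $A_{0},E_{0} \subset \R^{k + 1}$ with $\cH^{t_{0}}(A_{0}) > 0$ and $\Hd E_{0} \geq 2 - t_{0} - \epsilon$, such that almost every hyperplane through each point of $E_{0}$ misses $A_{0}$. If $t_{0} < 2$, use (a) with $\tau$ slightly above $t_{0}$, and embed $\R^{2}$ in $\R^{k + 1}$. If $t_{0} = 2$, then $k \geq 2$. Let $C \subset \R^{2}$ be the four-corner Cantor set, which has $\cH^{1}(C) > 0$ and is missed by almost every line. Take
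\[ A_{0} := \{r(1,c) : r \in [1,2], \, c \in C\} \subset \R^{3} \subset \R^{k + 1}, \qquad E_{0} := \{0\}. \]
In both cases set $A := [0,1]^{m - 1} \times A_{0}$ and $E := [0,1]^{m - 1} \times E_{0}$. The projection of a $\gamma$-random plane to $\R^{k + 1}$ is a uniformly random hyperplane, so these sets have the required properties.

(ii) Write $t = t_{0} + l$ with $t_{0} \in (1,2]$ and $l \in \{m - 1,\ldots,n - 2\}$. With $A_{0}$ from Lemma \ref{l:accessible}, let $A := A_{0} \times [0,1]^{l} \times \{0\} \subset \R^{n}$. For $\Theta \subset \R$, let $\cV(\Theta)$ consist of the $k$-planes given by equations
\[ x_{1} + \theta x_{2} + \sum_{i > l + 2} c_{i}x_{i} = 0, \qquad x_{j} = L_{j}(x_{2},x_{m + 2},\ldots,x_{n}) \quad (3 \leq j \leq m + 1). \]
Here $\theta \in \Theta$, while the numbers $c_{i}$ and the linear forms $L_{j}$ are arbitrary. These parameters are among the graph coordinates on $G(n,k)$, so for $\Theta \neq \emptyset$,
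\begin{equation}\label{eq:count} \Hd \cV(\Theta) = \Hd \Theta + (n - l - 2) + (m - 1)k = \Hd \Theta + N - l - 2. \end{equation}
Fix $y \in A$, and let $\Theta$ be the set of $\theta$ such that the fibre of $\pi_{\theta}$ through $(y_{1},y_{2})$ contains no other point of $A_{0}$. Exchanging the first two coordinates if necessary, we have $\Theta \neq \emptyset$, and $\Hd \cV(\Theta) \geq N - t - \epsilon$. If $x \in V \in \cV(\Theta)$ and $y + x \in A$, then $x_{i} = 0$ for $i > l + 2$, and hence $x_{1} = x_{2} = 0$. So $x$ is a linear function of $x_{m + 2},\ldots,x_{l + 2}$, and $\Hd (A \cap (y + V)) \leq l - m + 1 < t - m$.

(iii) Choose a non-integer $t_{1} \in (t,n)$ close to $t$, and write $t_{1} = \tau + l$ with $\tau \in (1,2)$ and $l$ an integer. With $Z,\Theta$ from (b), let $\mu$ be a $t$-Frostman probability measure on $Z \times [0,1]^{l} \times \{0\}$ with $I_{t}(\mu) < \infty$. Let $\mu^{V}$ be the orthogonal projection of $\mu$ to $V^{\perp}$. For $V \in \cV(\Theta)$, the first linear form defining $V$ maps $\spt \mu$ to a null set. So $\mu^{V}$ is singular, and
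\begin{equation}\label{eq:blowup} \delta^{-m}\mu((b + V)(\delta)) \to \infty \quad \text{for $\mu^{V}$ almost every } b. \end{equation}
By \eqref{eq:count}, $\Hd \cV(\Theta) = N - t_{1} > 0$.

For $\alpha \in (0,m)$, the exceptional set estimate of Falconer and Peres--Schlag \cite{Fa,PS} says that $I_{\alpha}(\mu^{V}) < \infty$ for all $V$ outside a set of dimension at most $\max\{0,mk + \alpha - t\}$. This is less than $N - t_{1}$ when $\alpha < m - (t_{1} - t)$. Hence, for a set of $V$ of dimension $N - t_{1}$, the points $b$ in \eqref{eq:blowup} form a set of dimension at least $\alpha$. By the coarea inequality \cite[2.10.25]{Fe}, the planes $b + V$ form a set of dimension at least $N - t_{1} + \alpha$. This number can be made arbitrarily close to $N + m - t$. \end{proof}

\end{document}
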